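\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\VV}{\mathcal V}
\newcommand{\DD}{\mathcal D}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathbb E}
\newcommand{\sn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator*{\Av}{Av}

\begin{document}
\title{Pointwise convergence of double averages for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ and $S$ be commuting measure preserving actions of a countable amenable group. We show that every two-sided F{\o}lner sequence has a subsequence $(F_k)$, independent of the actions and of the functions, along which the averages
$$\frac1{|F_k|}\sum_{g\in F_k}f_1(T_gx)f_2(T_gS_gx)$$
converge almost everywhere. The seminorm given by averages along squares controls this convergence.
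\end{abstract}
\maketitle

\section{Introduction}

In \cite{As}, I. Assani obtained the a.e. convergence of averages along cubes, and found that the factors governing their norm limits govern their pointwise limits as well. In the theory of norm convergence, cubes serve mainly to control multiple averages with a single parameter. One would like to have this control pointwise, and for all groups for which the norm theory is available.

Let $G$ be a countable amenable group. A \emph{system} $(X,\mu,T,S)$ is a probability space with two measure preserving left actions of $G$ such that $T_gS_h=S_hT_g$ for all $g,h$. For finite $F\subset G$ put
$$M_F(f_1,f_2)(x)=\frac1{|F|}\sum_{g\in F}f_1(T_gx)f_2(T_gS_gx).$$
In \cite{BMZ}, V. Bergelson, R. McCutcheon and Q. Zhang proved that these averages converge in $L^2$ along two-sided F{\o}lner sequences, and deduced a Roth theorem for $G$. T. Austin \cite{Au} extended the norm convergence to any number of actions. For a single function, E. Lindenstrauss \cite{Li} proved that every F{\o}lner sequence has a subsequence along which the pointwise ergodic theorem holds in all systems.

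The pointwise results known to us for $M_F(f_1,f_2)$ concern the integers. J. Bourgain \cite{Bo} treated two powers of one transformation, and S. Donoso and W. Sun \cite{DS} treated distal systems. L. Becker and P. Durcik \cite{BD} survey the problem for two commuting transformations. The recent preprint \cite{OA} proves variation estimates for its singular integral analogue, the triangular Hilbert transform. We prove the pointwise theorem for every countable amenable group.

\begin{theorem}
Every two-sided F{\o}lner sequence in $G$ has a subsequence $(F_k)$ with the following property. For every system and all $f_1\in L^p$, $f_2\in L^q$ with $1/p+1/q\le1$, the averages $M_{F_k}(f_1,f_2)$ converge a.e. If the F{\o}lner sequence consists of increasing finite subgroups, the whole sequence has this property.
\end{theorem}

The essential point is that the subsequence is chosen before the system and the functions. Passing to a subsequence is necessary in general, even for $G=\mathbb Z$ and $f_2=1$; see Remark 4 of \cite{As}.

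For a bounded real function $f$, the seminorm attached to squares \cite{Ho,CZ} is given by
$$\sn f^4=\lim_k\frac1{|F_k|}\sum_{g\in F_k}\big\|E(f\cdot f\circ T_g\mid\II_S)\big\|_2^2,$$
where $\II_S$ is the $\sigma$-algebra of $S$-invariant sets. In the next two statements $(F_k)$ is the sequence constructed for Theorem 1 and the functions are real and bounded.

\begin{theorem}
If $\sn{f_1}=0$, then $M_{F_k}(f_1,f_2)\to0$ a.e.
\end{theorem}

\begin{theorem}
If $T$ is weakly mixing and the actions $S$ and $(T_gS_g)$ are ergodic, then $M_{F_k}(f_1,f_2)\to\int f_1\,d\mu\int f_2\,d\mu$ a.e.
\end{theorem}

The proof uses no Fourier analysis. We write each function, at all scales simultaneously, as a structured part plus a uniform part. A structured part is described by a list of patterns, of total weight $W$. Pairing a structured part of $f_2$ with a uniform part of $f_1$ costs a factor $W$. In the opposite order it costs only $\log W$. Alternating these two estimates, we pass from an arbitrarily fine decomposition to a fixed one with summable errors.

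Several devices are borrowed. The greedy approximation in Lemma 3 comes from \cite{FK,TTV}. The leave-one-out count in the same lemma is the sampling lemma of computational geometry \cite{GW}, also known in learning theory as sample compression. Minimax arguments are customary for such decompositions, see \cite{TTV}. Lemma 4 is an upcrossing argument, and the grouping by density in Lemma 5 is familiar from weighted maximal inequalities. The transference is Calder\'on's. The extensions used at the end are due to B. Host \cite{Ho}, see also \cite{CZ,Au}.

\section{Proofs}

We write $\Av$ for the average over a finite set and $\EE$ for expectation over auxiliary random choices. The letter $C$ denotes constants depending only on the number $C_0$ below. For Theorems 1--3 we have $C_0=2$, so they do not depend on the group.

We use two results as stated here.
\begin{itemize}
\item \emph{Tilings} \cite{DHZ}. There are partitions $\mathcal T_j$ of $G$, each refining the next and each consisting of right translates of finitely many finite sets, such that $\sup_{A\in\mathcal T_j}|gA\triangle A|/|A|\to0$ for every $g\in G$.
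\item \emph{The linear theorem} \cite{Li}. If $(F_k)$ is a left F{\o}lner sequence which is tempered, that is $\sup_k|\bigcup_{j<k}F_j^{-1}F_k|/|F_k|<\infty$, then ergodic averages over $F_k$ converge a.e. for $L^1$ functions and their maximal function is of weak type $(1,1)$.
\end{itemize}

\subsection{Choice of the subsequence}

A \emph{frame} for $(F_k)$ consists of partitions $\PP_1,\VV_1,\PP_2,\VV_2,\dots$ of $G$ into finite tiles, each refining the next, and of finite symmetric sets
$$\{e\}\subset J_1\subset K_1\subset L_1\subset J_2\subset\cdots,$$
such that for all $B\in\PP_k$, $V\in\VV_k$ and $P\in\PP_{k+1}$,
\begin{gather}
BB^{-1}\subset J_k,\qquad VV^{-1}\subset K_k,\qquad K_k^2F_kK_k\subset L_k,\label{f1}\\
|J_k^3V|\le C_0|V|,\qquad |K_k^2F_kK_k|\le C_0|F_k|,\qquad |L_k^3P|\le C_0|P|.\label{f2}
\end{gather}
Let $B_k(b)\in\PP_k$ and $V_k(b)\in\VV_k$ be the tiles containing $b$. We call $k$ their level. A point $p$ is \emph{$k$-interior} if $L_kp\subset B_{k+1}(p)$. By \eqref{f1}, the tiles of $\PP_k$ meeting a set $U$ lie in $J_kU$, and those of $\VV_k$ lie in $K_kU$.

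\begin{lemma}
Every two-sided F{\o}lner sequence has a subsequence $(F_k)$ admitting a frame with $C_0=2$, such that $\bigcup J_k=G$, $|J_kF_k|\le(1+2^{-k})|F_k|$, and all but $2^{-k}|P|$ points of each $P\in\PP_{k+1}$ are $k$-interior. For increasing finite subgroups the whole sequence can be used.
\end{lemma}

\begin{proof}
Choose successively $\PP_k,J_k,\VV_k,K_k,F_k,L_k$. The partitions are taken far along $(\mathcal T_j)$, and $F_k$ far along the given sequence. Each requirement on them asks for approximate invariance under a finite set already chosen. The sets $J_k,K_k,L_k$ need only contain certain finite sets already determined, and we put the first $k$ elements of $G$ in $J_k$. For subgroups take $J_k=K_k=L_k=F_k$, and let $\PP_k=\VV_k$ consist of the cosets $F_kg$.
\end{proof}

A sequence with a frame is tempered, since $F_j^{-1}\subset K_k$ for $j<k$. We need Lindenstrauss's maximal inequality on $G$ itself, so we recall his argument.

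\begin{lemma}
If $h\ge0$ is finitely supported on $G$ and $\lambda>0$, then
$$\Big|\Big\{p:\ \sup_k\frac1{|F_k|}\sum_{b\in F_kK_kp}h(b)>\lambda\Big\}\Big|\le\frac C\lambda\sum_bh(b).$$
\end{lemma}

\begin{proof}
Put $E_k=F_kK_k$. Take finitely many points of the set on the left, each with a level $k$ witnessing the inequality. Go through the levels downwards. At level $k$ select each remaining point of that level independently with probability $1/|E_k|$. Then delete each point $p'$ of level $j<k$ for which $E_jp'$ meets a selected $E_kp$. Such points lie in $K_kE_kp$. If $\sigma$ is the sum of the sizes of the selected sets, the original number of points is therefore at most $(1+C_0)\EE\sigma$.

Given the higher levels, the number of selected sets of level $k$ containing $b$ has mean $m\le1$, and is positive with probability at least $1-e^{-m}\ge m/2$. It is positive for at most one $k$. So $b$ is covered at most twice in expectation, and $\lambda\,\EE\sigma\le2C_0\sum h$.
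\end{proof}

\subsection{A decomposition valid at all scales}

In this subsection and the next two, fix a frame, levels $k_0\le n$, and a number $N>0$. Unless otherwise stated, $k_0\le k\le n$.

We work on two copies of $G\times G$, called sheets. Points of the first are written $(a,b)$, points of the second $(c,b)$, and points of either $(y,b)$. A \emph{segment} of level $k$ is a set $\{y\}\times B$ with $B\in\PP_k$. Fix a point $\beta_B$ in each such tile. The \emph{windows} of level $k$ are the sets
$$V\times B\ \text{ on the first sheet},\qquad(\beta_B^{-1}V)\times B\ \text{ on the second},$$
where $V\in\VV_k$ and $B\in\PP_k$. Those of a given level partition the sheet. Tiles, segments and windows carry their levels, and an inclusion between two of them is understood to respect the order of the levels.

The \emph{hull} $Q^*$ of a window $Q$ of level $j$ is the union of the windows of level at most $j$ that meet it. We have
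\begin{equation}\label{hull}
|Q^*|\le C_0|Q|.
\end{equation}
On the first sheet $Q^*=Q$. On the second, let $Q=(\beta_B^{-1}V)\times B$ meet a window $Q'$ of level $k<j$, lying over $B'\subset B$, at a point $(c,b)$. If $(c',b')\in Q'$, then $\beta_{B'}c'\in K_k\beta_{B'}c$, so $\beta_Bc'\in J_jK_kJ_jV\subset J_j^3V$. Now use \eqref{f2}.

A \emph{process} is a family $\psi=(\psi_k)$ of real functions on one sheet. A single function is regarded as a constant process. Write $\langle f,g\rangle_B=\Av_Bfg$. For processes $\psi$ on the first sheet and $\chi$ on the second, put
$$A_k(\psi,\chi)(a,c)=\Av_{b\in F_kp}\big\langle\psi_k(a,\cdot),\chi_k(c,\cdot)\big\rangle_{B_k(b)},\qquad p=ac^{-1}.$$
The letter $p$ keeps this meaning below. Let $A^*(\psi,\chi)(a,c)$ be the maximum of $|A_k(\psi,\chi)(a,c)|$ over those $k$ for which $p$ is $k$-interior, and $0$ if there is none.

A \emph{test} of level $j$ is a pair $(Q,\phi)$, where $Q=R\times B$ is a window of level $j$ and $\phi:B\to[-1,1]$. For a process $r$ put
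$$\Omega_\lambda(r;Q,\phi)=\Big\{(y,b)\in Q:\ \max_{k\le j}\big|\langle r_k(y,\cdot),\phi\rangle_{B_k(b)}\big|>\lambda\Big\}.$$
A random process $r$ is \emph{$(\epsilon,\delta)$-uniform} if $|r_k|\le2$ and $\EE|\Omega_{3\epsilon}(r;Q,\phi)|\le\delta|Q|$ for every test.

A segment of level $k$ is \emph{active} for $\psi$ if $\psi_k$ and $\psi_{k+1}$ differ somewhere on it, with the convention $\psi_{n+1}=0$. A random process $\psi$ is \emph{$(\Lambda,W)$-structured} if $|\psi_k|\le1$ and the following two conditions hold.
\begin{enumerate}
\item[(S1)] The sizes of the active segments add up to at most $\Lambda N$.
\item[(S2)] The process comes with a random list of tests, its \emph{patterns}, with $\EE\sum|Q|\le WN$. Each active segment $\{y\}\times B$ of level $k$ on which $\psi_k$ is not identically zero is assigned a pattern $(Q,\phi)$, such that $Q$ contains the segment and $\psi_k(y,\cdot)=\phi$ on $B$.
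\end{enumerate}

\begin{lemma}
Let $0<\delta\le\epsilon\le1/2$, and let $u$ be a function on one sheet, with $|u|\le1$, supported on at most $N$ points. There is a random decomposition $u=\psi_k+r_k+e_k$ in which $\psi$ is $(2\epsilon^{-2},\delta^{-8/\epsilon^3})$-structured and $r$ is $(\epsilon,\delta)$-uniform. Moreover $|e_k|\le1$, and $e_k$ is supported on the segments of level $k$ contained in a random set $E$ with $\EE|E|\le C\epsilon N$.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the segments of level $n$ meeting the support of $u$. An \emph{atom} is a test $\alpha=(Q_\alpha,\phi_\alpha)$ such that $Q_\alpha$ meets $Z$ and $\phi_\alpha$ has values in $\epsilon\mathbb Z$. There are finitely many atoms. Fix an ordering of them.

\smallskip
\emph{The process attached to a set $\DD$ of atoms.}
Put $v_{n+1}=0$ and go through the levels downwards. On a segment $\{y\}\times B$ of level $k$, start with $v=v_{k+1}(y,\cdot)$. Look for an atom $\alpha\in\DD$ whose window contains the segment and for which
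$$|\langle u(y,\cdot)-v,\phi_\alpha\rangle_B|>\epsilon.$$
If there is one, use the first: replace $v$ by $v\pm\epsilon\phi_\alpha$, with the sign of this inner product, and truncate the values to $[-1,1]$. Repeat until there is none, and call the result $v_k(y,\cdot)$. Put $r_k=u-v_k$. These functions vanish outside $Z$.

Each step lowers $\sum_B(u-v)^2$ by at least $\epsilon^2|B|$. If $\nu(y,b)$ counts the steps made on segments containing $(y,b)$, it follows that
\begin{equation}\label{energy}
\sum_{y,b}\nu(y,b)\le\epsilon^{-2}N.
\end{equation}

\emph{Choice of $\DD$.}
Write $\Omega_\DD(\alpha)=\Omega_\epsilon(r;Q_\alpha,\phi_\alpha)$. This set is empty when $\alpha\in\DD$. If $(y,b)\in\Omega_\DD(\alpha)$, then the construction with $\DD\cup\{\alpha\}$ uses $\alpha$ on some segment containing $(y,b)$. Otherwise the two constructions would agree on all these segments, and the second would have stopped too early.

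Given numbers $t_\alpha\ge0$, put the atoms into $\DD$ independently with probabilities $\min(1,t_\alpha)$. By the preceding observation and independence,
$$t_\alpha\,\mathbb P\big((y,b)\in\Omega_\DD(\alpha)\big)\le\mathbb P\big(\alpha\text{ is used on a segment containing }(y,b)\big).$$
(For $t_\alpha\ge1$ the left side is zero.) Summing and using \eqref{energy},
$$\sum_\alpha t_\alpha\,\EE|\Omega_\DD(\alpha)|\le\epsilon^{-2}N.$$
Let $M=2\epsilon^{-2}\delta^{-1}$ and consider the finite matrix
$$\Pi(\DD,\alpha)=\epsilon^2M\frac{|\Omega_\DD(\alpha)|}{|Q_\alpha|}+\frac1{MN}\sum_{\alpha'\in\DD}|Q_{\alpha'}|.$$
For any probability vector $(w_\alpha)$, the choice $t_\alpha=w_\alpha MN/|Q_\alpha|$ shows that some $\DD$ has $\sum_\alpha w_\alpha\Pi(\DD,\alpha)\le2$. By the minimax theorem there is one random set $\DD$ with $\EE\,\Pi(\DD,\alpha)\le2$ for every $\alpha$. We use this set from now on. Thus
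\begin{equation}\label{mm}
\EE|\Omega_\DD(\alpha)|\le\delta|Q_\alpha|\quad\text{for all }\alpha,\qquad\EE\sum_{\alpha\in\DD}|Q_\alpha|\le2MN.
\end{equation}
Rounding the function of a test to multiples of $\epsilon$ changes its inner products with $r_k$ by at most $2\epsilon$. Hence $r$ is $(\epsilon,\delta)$-uniform.

\smallskip
\emph{The patterns.}
Let $E$ consist of the points where $\nu>\epsilon^{-3}$ and the points lying in $Q_\alpha^*$ for more than $M/\epsilon$ atoms $\alpha\in\DD$. By \eqref{hull}, \eqref{energy} and \eqref{mm}, $\EE|E|\le C\epsilon N$. Let $\psi_k$ be $0$ on the segments of level $k$ contained in $E$, and $v_k$ elsewhere. Put $e_k=v_k-\psi_k$.

An active segment not contained in $E$ is one on which a step was made. The active segments contained in $E$ are disjoint, and each lies in a segment on which a step was made. So \eqref{energy} gives (S1).

On an active segment not contained in $E$, the function $\psi_k$ is obtained from $0$ by a sequence of at most $\epsilon^{-3}$ signed atoms, all of whose windows contain the segment. Let $\alpha$ be one of lowest level among them, with $Q_\alpha=R\times B$. Performing the same steps on all of $B$ defines a function $\phi$, and we assign the pattern $(Q_\alpha,\phi)$. The hull of every window in the sequence contains $Q_\alpha$. Since $Q_\alpha\not\subset E$, at most $M/\epsilon$ atoms of $\DD$ have this property. So each $\alpha$ produces at most $(2M/\epsilon+1)^{1/\epsilon^3}\le\delta^{-7/\epsilon^3}$ patterns. As $2M\le\delta^{-5}\le\delta^{-1/\epsilon^3}$, (S2) follows from \eqref{mm}.
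\end{proof}

\subsection{Structured processes against uniform processes}

We first need a counting lemma on trees.

\begin{lemma}
Consider finitely many nested partitions of a finite set, with some tiles marked. Let $\Sigma$ be the union of the marked tiles, and $m(V)$ the size of the union of the marked tiles contained in $V$. Suppose that some points $a$ are given a starting tile $V(a)\ni a$, and that each marked tile $V$ has at most $\theta|V|$ points $a$ with $V\subset V(a)$. Then the number of points $a$ with $a\in V\subset V(a)$ for some marked $V$ is at most
$$2\theta|\Sigma|+2\sum_a\frac{m(V(a))}{|V(a)|}.$$
\end{lemma}

\begin{proof}
Call $V$ light if $m(V)\le|V|/2$. The last sum accounts for the points whose starting tile is not light. Let $\mathcal G_1$ be the family of maximal marked tiles. Let $\mathcal G_{t+1}$ consist of the maximal ones among the marked tiles which lie in a light tile lying in a member of $\mathcal G_t$. The total size of $\mathcal G_t$ is at most $2^{1-t}|\Sigma|$.

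Suppose $a\in V\subset V(a)$ with $V$ marked and $V(a)$ light. Let $t$ be the largest index such that $V(a)$ lies in a member of $\mathcal G_t$, or $t=0$ if there is none. Then $V$ lies in some $V'\in\mathcal G_{t+1}$. This tile does not contain $V(a)$, so $a\in V'\subset V(a)$. Each $V'$ accounts for at most $\theta|V'|$ such points.
\end{proof}

The logarithm in the next lemma is what makes the proof work.

\begin{lemma}
Let $\psi$ be a $(\Lambda,W)$-structured process on one sheet, with $\Lambda\ge1$ and $W\ge2$. Let $r$ be an $(\epsilon,\delta)$-uniform process on the other, independent of $\psi$ and its patterns. Let $\mathcal N$ be the number of pairs $(a,c)$ at which the maximal function $A^*$ of these two processes exceeds $7\epsilon$.
\begin{enumerate}
\item[(i)] If $\psi$ is on the second sheet, then $\EE\mathcal N\le C\epsilon^{-1}\delta(\Lambda+W)N$.
\item[(ii)] If $\psi$ is on the first sheet, then $\EE\mathcal N\le C\epsilon^{-1}\delta\Lambda N\log W$.
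\end{enumerate}
\end{lemma}

\begin{proof}
Of the two variables $a,c$, let $y$ be the one belonging to $\psi$ and $z$ the other. We fix $\psi$ with its patterns, and first take expectations over $r$ only. Call $b$ large at level $k$ if $|\langle\psi_k(y,\cdot),r_k(z,\cdot)\rangle_{B_k(b)}|>3\epsilon$. If $|A_k|>7\epsilon$, then more than $2\epsilon|F_k|$ points of $F_kp$ are large.

\smallskip
\emph{Active segments.}
Fix an active segment $\{y\}\times B$ of level $k$, and consider the points $(z,b)$ with $b\in B\cap F_kp$. If $y=a$, they satisfy $\beta_Bc\in J_kF_ka$. If $y=c$, they satisfy $a\in F_k^{-1}J_k\beta_Bc$. In both cases \eqref{f2} shows that they are covered by windows of level $k$ over $B$, of total size at most $C_0|F_k||B|$. Apply uniformity to these windows with the function $\psi_k(y,\cdot)$. The expected number of these points at which $b$ is large is at most $C_0\delta|F_k||B|$. Divide by $\epsilon|F_k|$ and sum over active segments. Apart from an expected number at most
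\begin{equation}\label{active}
C\epsilon^{-1}\delta\Lambda N
\end{equation}
of pairs $(a,c)$, at each level $k$ at most $\epsilon|F_k|$ of the large points of $F_kp$ come from active segments of that level.

\smallskip
\emph{Reduction to one pattern.}
Fix a pattern $(Q,\phi)$ of level $j$, lying over $B\in\PP_j$. Let $Y\subset Q$ be the union of the segments assigned to it. By (S1), the sum of $|Y|$ over all patterns is at most $\Lambda N$. For $k<j$ put
$$H_k=\big\{(z,b):\ b\in B,\ |\langle r_k(z,\cdot),\phi\rangle_{B_k(b)}|>3\epsilon\big\}.$$
For every window $Q'$ of level $l<j$ on the sheet of $r$,
\begin{equation}\label{H}
\EE\Big|Q'\cap\bigcup_{k\le l}H_k\Big|\le\delta|Q'|.
\end{equation}
For $k<j$, call $(a,c)$ \emph{$k$-bad} if $p$ is $k$-interior,
$$\{y\}\times B_{k+1}(p)\subset Y,\qquad\text{and}\qquad|\{b\in F_kp:(z,b)\in H_k\}|>\epsilon|F_k|.$$
Call it bad if it is $k$-bad for some $k$.

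Every pair counted by $\mathcal N$ and not by \eqref{active} is bad for some pattern. Indeed, for some $k$ the point $p$ is $k$-interior, and there are more than $\epsilon|F_k|$ large points $b\in F_kp\subset B_{k+1}(p)$ with $\psi_k(y,\cdot)=\psi_{k+1}(y,\cdot)$ on $B_k(b)$. In particular $\psi_{k+1}$ is not identically zero on $\{y\}\times B_{k+1}(p)$. There it agrees with the pattern of the lowest active segment containing this segment. It remains to count the bad pairs of our fixed pattern.

\smallskip
\emph{Proof of (i).}
Here $Q=(\beta_B^{-1}V)\times B$ and $z=a$. A bad pair has $p\in B$, so $a=pc\in J_jV$. Applying Lemma 2 for each $a$, we find at most
$$C\epsilon^{-1}\Big|(J_jV\times B)\cap\bigcup_{k<j}H_k\Big|$$
bad pairs. The set $J_jV\times B$ is covered by windows of level $j-1$ lying in $J_j^2V\times B$. By \eqref{f2} and \eqref{H}, the expected number of bad pairs is at most $C\epsilon^{-1}\delta|Q|$. Sum over the patterns and use (S2).

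\smallskip
\emph{Proof of (ii).}
Now $y=a$ and $z=c$. Say that $c$ \emph{hits} the tile $V_k(a)$ if $(a,c)$ is $k$-bad. Let $m_c(V)$ be the size of the union of the tiles contained in $V$ which $c$ hits. We claim that for $V\in\VV_l$, $P\in\PP_{l+1}$ and $l<j$,
\begin{equation}\label{key}
\EE\sum_{c\in P^{-1}V}m_c(V)\le C\epsilon^{-1}\delta|V||P|.
\end{equation}
If $c$ hits a tile of level $k$, then every $a'$ in that tile satisfies
$$|\{b\in F_kK_ka'c^{-1}:(c,b)\in H_k\}|>\epsilon|F_k|.$$
For $k<l$ we have $F_kK_k\subset J_l$, and we apply Lemma 2. For $k=l$ the tile is $V$ itself. This gives
\begin{align*}
m_c(V)\le{}&\frac C\epsilon\Big|\Big\{b:\ bc\in J_lV,\ (c,b)\in\bigcup_{k<l}H_k\Big\}\Big|\\
&+\frac{|V|}{\epsilon|F_l|}\big|\{b:\ bc\in F_lV,\ (c,b)\in H_l\}\big|.
\end{align*}
For $c\in P^{-1}V$ we have $Vc^{-1}\subset K_lP$. So all the points $b$ occurring here lie in $L_l^2P$, and their tiles in $\PP_{l-1}$ or $\PP_l$ lie in $L_l^3P$, a set of size at most $C_0|P|$. Cover the points $(c,b)$ of the first term by windows $(\beta_{B'}^{-1}V')\times B'$ of level $l-1$. For each $B'$ the tiles $V'$ needed lie in $J_l^3V$, so the total size is at most $C_0^2|V||P|$. Cover those of the second term by windows of level $l$. The tiles $V'$ now lie in $K_l^2F_lK_lv$, for any fixed $v\in V$, so the total size is at most $C_0^2|F_l||P|$. These covers do not depend on $r$, and \eqref{key} follows from \eqref{H}.

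A \emph{block} is a set $D=V\times P\subset Q$ with $V\in\VV_k$, $P\in\PP_{k+1}$ and $k<j$. Two blocks are nested or disjoint. Put $s_0=\lceil\log_2W\rceil$. A block has type $s\in\{1,\dots,s_0\}$ if
$$2^{-s}<\frac{|Y\cap D|}{|D|}\le2^{1-s},$$
and type $s_0+1$ if this density is at most $2^{-s_0}$. Let $\mathcal M_s$ be the family of blocks maximal among those of type $s$. Its members are disjoint, so
\begin{equation}\label{types}
\sum_{s=1}^{s_0+1}2^{-s}\sum_{D\in\mathcal M_s}|D|\le s_0|Y|+\frac{|Q|}W.
\end{equation}

Fix $c$ and $s$. We apply Lemma 4 to the partitions $\VV_k$, $k<j$. The starting tile of $a$ is $V_k(a)$, where $k<j$ is the largest level with $\{a\}\times B_{k+1}(ac^{-1})\subset Y$, if there is one. Mark $V_k(a)$ when $(a,c)$ is $k$-bad and the block $V_k(a)\times B_{k+1}(p)$ has type $s$. For such a block $V\times P$ we have $Vc^{-1}\subset K_kp\subset P$, because $p$ is $k$-interior. So every $a'\in V$ whose starting tile contains $V$ satisfies $\{a'\}\times P\subset Y$. The hypothesis of Lemma 4 therefore holds with $\theta=2^{1-s}$.

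We sum the conclusion of that lemma over $c$. Each marked tile lies in some $V$ with $V\times P\in\mathcal M_s$ and $c\in P^{-1}V$. By \eqref{key}, the first terms contribute in expectation at most
$$C\epsilon^{-1}\delta\,2^{-s}\sum_{D\in\mathcal M_s}|D|.$$
For the second terms, split $Y$ into its maximal segments of level at most $j$. Such a segment $\{a\}\times P$ of level $k+1$ gives the starting tile $V=V_k(a)$ exactly for $c\in P^{-1}a\subset P^{-1}V$. By \eqref{key} it contributes at most $C\epsilon^{-1}\delta|P|$. So the second terms contribute at most $C\epsilon^{-1}\delta|Y|$.

Summing over $s$ with \eqref{types}, the expected number of bad pairs is at most
$$C\epsilon^{-1}\delta\big(|Y|\log W+|Q|/W\big).$$
Sum over the patterns, use (S1) and (S2), and add \eqref{active}.
\end{proof}

\subsection{The maximal estimate on the group}

Put $\epsilon_m=2^{-m}$ and $\delta_m=\exp(-\epsilon_m^{-5})$ for $m\ge1$.

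\begin{lemma}
Let $u_1$, $u_2$ be functions on the first and second sheets, bounded by $1$ and each supported on at most $N$ points. If $u_1$ is $(\epsilon_{m_0},\delta_{m_0})$-uniform, then
$$\big|\{A^*(u_1,u_2)>C\epsilon_{m_0}^{1/2}\}\big|\le C\epsilon_{m_0}^{1/2}N.$$
\end{lemma}

\begin{proof}
By Lemma 3 choose mutually independent decompositions
$$u_1=\psi^m+r^m+e^m\quad(m>m_0),\qquad u_2=\chi^m+s^m+\tilde e^m\quad(m\ge m_0),$$
with parameters $(\epsilon_m,\delta_m)$ and $(\epsilon_m,\epsilon_m^{12})$ respectively. Put $r^{m_0}=u_1$ and $\psi^{m_0}=e^{m_0}=0$. Then
\begin{align*}
A_k(r^m-r^{m+1},u_2)={}&A_k(r^m-r^{m+1},\chi^m)+A_k(\psi^{m+1}-\psi^m,s^m)\\
&+A_k(r^m-r^{m+1},\tilde e^m)+A_k(e^{m+1}-e^m,s^m).
\end{align*}
Write $\epsilon=\epsilon_m$. By Lemma 5(i), the maximal function of the first term exceeds $14\epsilon$ at an expected number of pairs at most
$$C\epsilon^{-1}\exp(-\epsilon^{-5})\big(\epsilon^{-2}+\epsilon^{-96/\epsilon^3}\big)N\le C\epsilon N.$$
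For $\psi^m$ and $\psi^{m+1}$ we have $\Lambda\le C\epsilon^{-2}$ and $\log W\le C\epsilon^{-8}$. By Lemma 5(ii), the corresponding number for the second term is at most
$$C\epsilon^{-1}\epsilon^{12}\epsilon^{-2}\epsilon^{-8}N=C\epsilon N.$$
The last two terms are bounded by $C$ times the sum of three averages $\Av_{b\in F_kp}1_E(y,b)$, each with $\EE|E|\le C\epsilon N$. Apply Lemma 2 for each $y$, with $\lambda=\epsilon^{1/2}$. Altogether,
\begin{equation}\label{step}
\EE\big|\{A^*(r^m-r^{m+1},u_2)>C\epsilon_m^{1/2}\}\big|\le C\epsilon_m^{1/2}N.
\end{equation}

Since $u_2$ has finite support, the nonzero inner products entering $A^*(r^m,u_2)$ come from a finite set of tests $(Q,u_2(c,\cdot))$ that does not depend on $m$. For each of them $\Omega_{3\epsilon_m}$ is nonempty with probability at most $\delta_m|Q|$. So for some large $m_1$, with probability at least $2/3$ we have $A^*(r^{m_1},u_2)\le3\epsilon_{m_1}$ everywhere. Finally,
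$$A^*(u_1,u_2)\le A^*(r^{m_1},u_2)+\sum_{m_0\le m<m_1}A^*(r^m-r^{m+1},u_2).$$
The left side is not random. Summing \eqref{step} and using Markov's inequality, we find an outcome that gives the stated bound.
\end{proof}

\subsection{Proof of Theorem 2}

From now on $(F_k)$ and its frame are given by Lemma 1. Passing to the factor generated by $f_1$ and $f_2$, we may assume that $X$ is standard Borel. Let $\mu_S=\mu\times_{\II_S}\mu$. This measure is invariant under $T\times T$, and by the mean ergodic theorem
$$\sn f^4=\big\|E(f\otimes f\mid\II_{T\times T})\big\|_{L^2(\mu_S)}^2.$$
Theorem 2 is contained in the following statement.

\begin{lemma}
For each $\epsilon>0$ there is $\gamma>0$ such that, in any system, if $f_1,f_2$ are real and bounded by $1$ and $\sn{f_1}<\gamma$, then
$$\mu\Big\{\limsup_k|M_{F_k}(f_1,f_2)|>\epsilon\Big\}\le\epsilon.$$
\end{lemma}

\begin{proof}
Fix a large $m$ and put $\gamma=\epsilon_m^2\delta_m$. For finite $V,B\subset G$ let
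$$\kappa_{V,B}(x)=\max_{\phi:B\to[-1,1]}\ \Av_{a\in V}\Big|\Av_{b\in B}f_1(T_bS_ax)\phi(b)\Big|.$$
Two applications of the Cauchy--Schwarz inequality give
$$\kappa_{V,B}(x)^4\le\Av_{b,b'\in B}\Big|\Av_{a\in V}f_1(T_bS_ax)f_1(T_{b'}S_ax)\Big|^2.$$
Let first $V$ and then $B$ run through a F{\o}lner sequence. By the mean ergodic theorem for $S$, and then for $T\times T$, the integral of the right side tends to $\sn{f_1}^4$. So we can fix $V_0,B_0$ with $\int\kappa_{V_0,B_0}\,d\mu<\gamma$. By Lemma 1 the tiles are asymptotically left invariant. Hence, uniformly in $x$, $V\in\VV_k$ and $B\in\PP_k$,
$$\kappa_{V,B}(x)\le\Av_{a\in V,\,b\in B}\kappa_{V_0,B_0}(T_bS_ax)+o(1)\qquad(k\to\infty).$$
For all large $k_0$ we therefore have $\int\kappa_{V,B}\,d\mu\le\gamma$ for every window $V\times B$ of level $k_0$.

Fix such a $k_0$, a level $n\ge k_0$, a tile $P\in\PP_{n+1}$ and a point $x$. Consider the windows $V\times B$ of level $k_0$ that meet $P\times L_nP$. Their total size is at most $N=C_0^2|P|^2$. Call one of them good if $\kappa_{V,B}(x)\le\epsilon_m\delta_m$, and let $U_x$ be the union of the others. Then $\int|U_x|\,d\mu\le\epsilon_mN$. Define
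\begin{align*}
u_1(a,b)&=f_1(T_bS_ax)&&\text{on the good windows},\\
u_2(c,b)&=f_2(T_bS_{bc}x)&&\text{if }b\in L_nP\text{ and }bc\in L_nP,
\end{align*}
and let both vanish elsewhere. Each is supported on at most $N$ points. For any test $(Q,\phi)$, Doob's inequality in the variable $b$ gives
$$|\Omega_{3\epsilon_m}(u_1;Q,\phi)|\le\frac1{3\epsilon_m}\sum_{(a,b)\in Q}\big|\langle u_1(a,\cdot),\phi\rangle_{B_{k_0}(b)}\big|\le\delta_m|Q|.$$
Thus Lemma 6 applies.

Let $a,p\in P$ and $c=p^{-1}a$. Substituting $b=gp$,
$$M_{F_k}(f_1,f_2)(T_pS_ax)=\Av_{b\in F_kp}f_1(T_bS_ax)f_2(T_bS_{bc}x).$$
Replacing the summand by its average over $B_k(b)$ changes this by at most $2|J_kF_k\setminus F_k|/|F_k|\le2^{1-k}$. Consequently, for $k_0\le k\le n$,
$$|M_{F_k}(f_1,f_2)(T_pS_ax)|\le|A_k(u_1,u_2)(a,c)|+\Av_{b\in F_kp}1_{U_x}(a,b)+2^{1-k}.$$
All but $2^{1-k_0}|P|$ points $p\in P$ are $k$-interior for all these $k$. Apply Lemma 6 to the first term and Lemma 2 to the second. Then integrate in $x$ and divide by $|P|^2$. We obtain
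$$\mu\Big\{\max_{k_0\le k\le n}|M_{F_k}(f_1,f_2)|>C\epsilon_m^{1/2}+2^{1-k_0}\Big\}\le C\epsilon_m^{1/2}+2^{1-k_0}.$$
Let $n\to\infty$. The lemma follows if $m$, and then $k_0$, were taken large enough.
\end{proof}

\subsection{Proof of Theorem 1}

Suppose first that $f_1,f_2$ are real and bounded by $1/2$. Fix $\epsilon>0$ and let $\gamma$ be given by Lemma 7. Among all standard Borel extensions of the system, choose one in which $\|E(f_1\mid\II_T\vee\II_S)\|_2^2$ is less than $\gamma^8$ below its supremum. We rename it $(X,\mu,T,S)$, and put
$$h=E(f_1\mid\II_T\vee\II_S),\qquad f=f_1-h.$$

We claim that $\sn f<\gamma$. Let $\mu^*=\mu_S\times_{\II_{T\times T}}\mu_S$, with coordinates $((x_{00},x_{01}),(x_{10},x_{11}))$. It is invariant under $T^*=T\times T\times\mathrm{id}\times\mathrm{id}$. The formula
$$\int\bigotimes_\omega\varphi_\omega\,d\mu^*=\lim_k\Av_{g\in F_k}\int E(\varphi_{00}\cdot\varphi_{10}\circ T_g\mid\II_S)\,E(\varphi_{01}\cdot\varphi_{11}\circ T_g\mid\II_S)\,d\mu$$
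shows that it is also invariant under $S^*=S\times\mathrm{id}\times S\times\mathrm{id}$. So $(X^4,\mu^*,T^*,S^*)$ extends $X$ through $x_{00}$. The function $f(x_{01})f(x_{10})f(x_{11})$ is bounded by $1$ and measurable for $\II_{T^*}\vee\II_{S^*}$. By Pythagoras' theorem and the choice of the extension,
$$\sn f^4=\int f^{\otimes4}\,d\mu^*\le\big\|E(f(x_{00})\mid\II_{T^*}\vee\II_{S^*})\big\|_2<\gamma^4.$$

The function $h$ is an $L^1$ limit of finite sums of products $uv$, where $u,v$ are bounded, $u$ is $T$-invariant and $v$ is $S$-invariant. For such a product
$$M_{F_k}(uv,f_2)(x)=u(x)\Av_{g\in F_k}(vf_2)(T_gS_gx),$$
which converges a.e. by the linear theorem. By the maximal inequality for $T$, the averages $M_{F_k}(h,f_2)$ converge a.e. as well. Lemma 7, applied to $f$, now shows that the upper and lower limits of $M_{F_k}(f_1,f_2)$ differ by at most $2\epsilon$ outside a set of measure at most $\epsilon$. This statement passes back to the original system, and $\epsilon$ is arbitrary.

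This proves the theorem for bounded functions. In general, apply H\"older's inequality to the average over $F_k$ and use the maximal inequalities for $T$ and $(T_gS_g)$. They show that the supremum over $k$ of the error made by truncating $f_1$ and $f_2$ tends to zero in measure as the height of truncation grows. \qed

\subsection{Proof of Theorem 3}

Let $f=f_1-\int f_1\,d\mu$. Since $S$ is ergodic,
$$\sn f^4=\lim_k\Av_{g\in F_k}\Big|\int f\cdot f\circ T_g\,d\mu\Big|^2,$$
and this is zero because $T$ is weakly mixing. By Theorem 2 we may replace $f_1$ by its integral. The linear theorem for the action $(T_gS_g)$ finishes the proof. \qed

\medskip
\noindent{\bf Remarks}
\begin{itemize}
\item Let $A\subset X$ be measurable. For a.e. $x\in A$, the set of $g$ with $T_gx\in A$ and $T_gS_gx\in A$ has a density along $(F_k)$, and this density is positive. Indeed, let $A'\subset A$ be the set where it vanishes. Then the averages of $\mu(A'\cap T_g^{-1}A'\cap(T_gS_g)^{-1}A')$ tend to zero, and by the Roth theorem of \cite{BMZ} this forces $\mu(A')=0$.

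\item For $G=\mathbb Z^d$ the argument gives convergence along all the cubes $[1,R]^d$. Fix integers $q\ge1$, $s$ large in terms of $q$ and $d$, and $0\le i<s$. Put $\ell_k=(d+2)^{i+sk}$ and $F_k=[1,q\ell_k]^d$. For each $t=0,\dots,d$ we get a frame with $C_0=7^d$ by taking $J_k=K_k=[-\ell_k,\ell_k]^d$, $L_k=[-(q+3)\ell_k,(q+3)\ell_k]^d$, and for $\PP_k=\VV_k$ the grid of side $\ell_k$ shifted by $t\ell_k/(d+1)$ in every coordinate. Each point is $k$-interior for at least one $t$. Run the proof of Lemma 7 for these $d+1$ frames, with $P$ a large cube. The error $2^{1-k}$ becomes $O_d(1/q)$. Finally, every large $R$ is within a factor $1+1/q_0$ of some $q(d+2)^j$ with $q_0\le q<(d+2)q_0$. So Lemma 7, and with it Theorems 1--3, holds for the full sequence of cubes.

\item Lindenstrauss's theorem holds along every tempered F{\o}lner sequence. We have not decided whether Theorem 1 does. Nor have we treated three or more commuting actions, for which norm convergence is known by \cite{Au}.
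\end{itemize}

\end{document}
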